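\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ue}{{\underline\eta}}
\newcommand{\nil}{{\rm nil}}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Res}{Res}

\title{Thom series of multisingularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

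\begin{document}
\maketitle

\begin{abstract}
The class of the locus over which a generic holomorphic map has several prescribed singularities is assembled from residual polynomials. We prove that the residual polynomials of any multisingularity, in all relative dimensions, are given by one series with a rational generating function. This answers a question of Kazarian. The function is obtained from his formula for one singular point by admitting algebras that are not nilpotent. A second formula covers all hypersurface multisingularities, including any number of nodes, with a kernel that does not depend on the dimension. We derive closed formulas for infinite families, among them a Porteous formula for two points of arbitrary coranks.
\end{abstract}

\section{Introduction}

Multisecant lines, multitangent hyperplanes and $r$-nodal members of a linear system are all counted as fibres of a map with several special points. Such a collection of points is called a multisingularity. For maps of corank one, multiple point formulas were developed by Kleiman~\cite{Kl}. Kazarian~\cite{K03} proposed the general form of the answer: the class of a multisingularity is a sum of products of direct images of \emph{residual polynomials} in the relative Chern classes. Their existence was proved by Ohmoto~\cite{O}; for hypersurfaces in a linear system, universal formulas were established earlier in~\cite{LT,Re}. These proofs give no formula for the polynomials. Most known values come from Rim\'anyi's interpolation method, see~\cite{K03,KR}, which requires a classification of singularities up to the given codimension.

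Much more is known for one singular point. Feh\'er and Rim\'anyi~\cite{FR} showed that the Thom polynomials of a fixed local algebra, for varying relative dimension~$\ell$, form a single \emph{Thom series}. B\'erczi and Szenes~\cite{BS} expressed the series of Morin singularities by rational functions. Kazarian~\cite{K17} did so for all algebras by means of the non-associative Hilbert scheme. In the last section of~\cite{K17} he reported experiments suggesting a similar stabilization for multisingularities, and raised the problem of explaining it. For up to four regular points the series are known, see Marangell and Rim\'anyi~\cite{MR}.

We solve this problem for all multisingularities (Theorem~\ref{main}). Kazarian's function has denominator $\prod_{i\le j<k}(t_k-t_i-t_j)$, and its numerator contains the multidegree of a variety of nilpotent multiplication tables. Replace $j<k$ by $j\le k$ and the local algebra by the product of the local algebras. We show that the resulting function generates the residual polynomials, with no correction terms.

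For hypersurfaces the local algebras in this formula grow with the dimension. Theorem~\ref{hyp} removes this dependence by using Tjurina algebras. In particular, one rational function of $r$ variables gives the residual polynomial of $r$ nodes in every dimension. As in~\cite{K17}, the numerators are multidegrees of explicit affine varieties. They can be computed by elimination, without any classification, but we do not have closed expressions for all of them. We find them for $\Sigma^i\Sigma^j$ with arbitrary $i,j$, and for several further infinite families.

The closest earlier work is in the preprints~\cite{BS2,B}. They state residue formulas, for multiple points and for geometric subsets of Hilbert schemes respectively, in terms of a single algebra produced by a collision along a curve. We do not use these statements. In~\cite{B} this algebra is defined for monomial algebras, and the formula requires its locus to have codimension $r-1$. This fails in general: two copies of $\C[x,y]/(x^2,y^2)$ give $\C[x,y]/(x^4,y^2)$, and the dimension of the automorphism group jumps from $8$ to~$10$. Our formula needs no information about which collisions occur. Non-associative models of nested Hilbert schemes also appear in~\cite{BM}, where a residue formula is obtained for a virtual class on a punctual locus.

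The proof has three steps. A form of the sieve of Li~\cite{Li} and Rennemo~\cite{Re} shows that the connected part of a local integral is, after normalization, a polynomial. This polynomial is unchanged when the same line is added to the source and the target, so we may assume that the target has a trivial summand. (Such a summand is a familiar link between multiple points and singularities, see~\cite{Lip}.) Its Euler class then cuts out exactly the nilpotent tables, where Kazarian's construction applies.

Section~\ref{s2} recalls residual polynomials. The theorems are stated in Section~\ref{s3} and their numerators are defined in Section~\ref{s4}. Sections~\ref{s5}--\ref{s7} contain the proofs, Section~\ref{s8} the computations, and Section~\ref{s9} some questions. We work over~$\C$, and all Chow and cohomology groups have rational coefficients.

\section{The notion of residual polynomial}\label{s2}

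\subsection{Multisingularity classes}

A \emph{type} is an isomorphism class of finite dimensional local algebras, or an irreducible algebraic family of such algebras of constant dimension. We say that a type $\eta$ \emph{describes} a contact class of germs $(\C^m,0)\to(\C^{m+\ell},0)$ if the class is dense among the germs vanishing on some subscheme of type $\eta$ at the origin, and its generic germ vanishes on exactly one such subscheme.

A class with finite local algebra is described by that algebra, and a given algebra arises in this way for all large~$\ell$. For $\ell<0$, the class of a $k$-determined germ $f$ is described by $\cO/((f)+\fm^{k+1})$. The algebra $\Sigma^j=\C[x_1,\dots,x_j]/\fm^2$ describes the germs whose derivative has a $j$-dimensional kernel, whenever $j+\ell>0$. We write $A_k=\C[x]/(x^{k+1})$, so that $A_0=\Sigma^0$ and $A_1=\Sigma^1$.

A \emph{multisingularity} is a tuple $\ue=(\eta_1,\dots,\eta_r)$ of types. Suppose that they describe finitely determined classes of non-submersive germs of relative dimension~$\ell$. Let $f:X\to Y$ be a generic proper map of smooth quasi-projective varieties with $\dim Y-\dim X=\ell$. For a nonempty $J\subset\{1,\dots,r\}$ consider the tuples $(x_j)_{j\in J}$ of distinct points with a common image such that $f$ has the singularity $\eta_j$ at~$x_j$. Let $n_J(f)$ be the direct image in $Y$ of the class of the closure of this set.

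For any collection $(\sigma_J)$ of elements of a commutative ring, define its \emph{connected parts} $\sigma^c_J$ recursively by
\[
\sigma_J=\sum_{J=J_1\sqcup\dots\sqcup J_s}\sigma^c_{J_1}\cdots\sigma^c_{J_s},
\]
the sum being over unordered partitions into nonempty subsets.

\begin{theorem}[Ohmoto~\cite{O}; formulated in~\cite{K03}]\label{exist}
There are homogeneous polynomials $R_J\in\Q[c_1,c_2,\dots]$, depending only on $\ell$ and $(\eta_j)_{j\in J}$, such that $n^c_J(f)=f_*R_J$ for all such~$f$, where $c_i=c_i(f^*TY-TX)$.
\end{theorem}

The polynomial $R_\ue=R_{\{1,\dots,r\}}$ is the \emph{residual polynomial} of~$\ue$. For $r=1$ it is the Thom polynomial. We use Theorem~\ref{exist} only to know that $R_\ue$ exists. It will be identified on the following maps.

\subsection{Test maps}

Let $M$ be a smooth projective toric variety of dimension~$m$ and $F$ a sum of $n=m+\ell\ge1$ equivariant line bundles. We use the torus of $M$ times the torus scaling the summands. Put $V=H^0(M,F)$ and consider the projection
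\[
f:\{(x,s)\in M\times V: s(x)=0\}\longrightarrow V .
\]
We take $F$ so ample that $V\to H^0(F|_Z)$ is onto for all finite subschemes $Z$ of length up to a large bound. Then $f$ is generic, and so are its finite dimensional Borel constructions. We call $f$ a \emph{test map}. Its relative Chern classes are $c_i(F-TM)$, and $f_*\alpha=\int_M e(F)\alpha$ for an equivariant class $\alpha$ on~$M$. Here $e$ is the Euler class.

Let $H_J(M)\subset M^J\times\Hilb(M)$ be the closure of the set of pairs $((x_j),Z)$, where the $x_j$ are distinct and $Z$ is a union of subschemes of types $\eta_j$ supported at~$x_j$. It is irreducible or empty. The sections vanishing on $Z$ form a subbundle of $H_J(M)\times V$, which is birational to the variety of tuples defining~$n_J(f)$. Therefore
\begin{equation}\label{test}
n_J(f)=\int_{H_J(M)}e\bigl(H^0(F|_Z)\bigr).
\end{equation}

Denote by $a_1,\dots,a_m$ and $b_1,\dots,b_n$ the Chern roots of $TM$ and~$F$.

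\begin{lemma}\label{unique}
Let $D(a,b)$ be a homogeneous polynomial of degree at least~$m$, symmetric in~$a$, with $D(a,0)=0$. If $\int_MD=0$ for all test maps with the given $m$ and~$n$, then $D=0$.
\end{lemma}

\begin{proof}
Twisting $F$ by the $d$th power of an ample bundle gives an integral that is polynomial in~$d$. So the integrals vanish without any ampleness assumption. We use induction on~$m$, the case $m=0$ being clear.

Write $D=\sum_j a_m^jD_j$. For a pair $(M',F')$ of dimension $m-1$ with torus~$T'$, let $I_j(\lambda)=\int_{M'}D_j$, a homogeneous polynomial on the Lie algebra of~$T'$. A cocharacter $d$ of $T'$ defines a toric bundle over $\mathbb P^1$ with fibre $(M',F')$. Localization on $\mathbb P^1$, with tangent weights $\pm h$, gives
\[
\sum_jh^jI_j(\lambda)=\sum_j(-h)^jI_j(\lambda+hd).
\]
Since $d$ is arbitrary, every $I_j$ is constant. Thus $I_j=0$ if $\deg D_j\ge m$, and for these $j$ we get $D_j=0$ by induction. If $\deg D=m+s$, it follows that $D$ is divisible by $a_m^{s+1}$, and hence by $(a_1\cdots a_m)^{s+1}$. Each monomial of $D$ also involves~$b$, so its degree would exceed $m+s$. Hence $D=0$.
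\end{proof}

Applied to $D=e(F)(R-R')$, the lemma shows that the equality $n^c_J(f)=f_*R$ for test maps determines the polynomial $R(c(F-TM))$ in $a$ and~$b$. For large $m$ this determines $R$ itself.

\section{Main theorems}\label{s3}

Let $Q_j$ be an algebra of type $\eta_j$ and set $\mu=\dim Q_1+\dots+\dim Q_r-1$. Introduce the function
\begin{equation}\label{K}
K(t_1,\dots,t_\mu)=\frac{\displaystyle\prod_{1\le i<j\le\mu}(t_j-t_i)}{\displaystyle\prod_{1\le i\le j\le k\le\mu}(t_k-t_i-t_j)} .
\end{equation}
Rational functions are expanded in the domain $t_1\ll\dots\ll t_\mu$: first in $t_\mu^{-1}$, then in $t_{\mu-1}^{-1}$, and so on. We write $\Res$ for the coefficient of $(t_1\cdots t_\mu)^{-1}$.

\begin{theorem}\label{main}
Let $\ue$ be any multisingularity and let $P_\ue(t_1,\dots,t_\mu)$ be the polynomial of Section~\ref{s4}, which does not depend on~$\ell$. Write
\[
K\cdot P_\ue=\sum\psi_{i_1,\dots,i_\mu}\,t_1^{i_1}\cdots t_\mu^{i_\mu}.
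\]
Then in every relative dimension $\ell$ in which $R_\ue$ is defined,
\[
R_\ue=\sum\psi_{i_1,\dots,i_\mu}\,c_{\ell+1+i_1}\cdots c_{\ell+1+i_\mu}.
\]
\end{theorem}

Here $c_0=1$ and $c_i=0$ for $i<0$. The last sum is finite because $KP_\ue$ is homogeneous. In terms of Chern roots, with $\sum c_i=\prod(1+b_j)/\prod(1+a_s)$, the theorem reads
\begin{equation}\label{roots}
R_\ue=\Res\Bigl(K\,P_\ue\prod_{k=1}^\mu\frac{\prod_j(t_k+b_j)}{\prod_s(t_k+a_s)}\Bigr).
\end{equation}

Put $\Delta_\lambda=\det(c_{\lambda_i-i+j})$. By the Vandermonde determinant formula, the rule of the theorem sends $t^\alpha\prod_{i<j}(1-t_i/t_j)$ to $\Delta_{\ell+1+\alpha_1,\dots,\ell+1+\alpha_\mu}$. This gives the Schur form of the theorem.

\begin{corollary}\label{schur}
Let $\widetilde K$ be~\eqref{K} with the numerator replaced by $\prod_k t_k^{k-1}$. Then $R_\ue$ is obtained from the expansion of $\widetilde KP_\ue$ by replacing each $t^\alpha$ with $\Delta_{\ell+1+\alpha_1,\dots,\ell+1+\alpha_\mu}$.
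\end{corollary}

Marangell and Rim\'anyi~\cite{MR} related multiple points in relative dimension $\ell$ to Morin singularities in relative dimension $\ell-1$. Our proof yields a relation of this kind for every multisingularity.

\begin{corollary}\label{vanish}
The polynomial $R_\ue$ of relative dimension $\ell$ vanishes, in cohomology, on the Chern classes of any map of relative dimension $\ell-1$ whose local algebras all have dimension at most~$\mu$.
\end{corollary}

We turn to hypersurfaces. Let $X$ be the zero locus of a section of a line bundle $L$ on a smooth proper family of $m$-folds over~$Y$. The projection $f:X\to Y$ has $\ell=1-m$ and
\begin{equation}\label{chyp}
1+c_1+c_2+\dots=\frac{1+u}{(1+a_1)\cdots(1+a_m)},
\end{equation}
where $u=c_1(L)$ and the $a_s$ are the roots of the relative tangent bundle of the family. Let $g_1,\dots,g_r$ be isolated hypersurface singularities, considered up to adding squares of new variables. Their Tjurina algebras $\cO/(g_j,\partial g_j)$ do not depend on the number of variables. Let $\underline\tau$ be the tuple of these algebras, and now let $\mu+1$ be the sum of their dimensions.

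\begin{theorem}\label{hyp}
Let $\widehat P_{\underline\tau}(t_1,\dots,t_\mu,u)$ be the polynomial of Section~\ref{s4}, which does not depend on~$m$. For every $m\ge1$ not less than the coranks of the~$g_j$, the residual polynomial of $(g_1,\dots,g_r)$ evaluated on~\eqref{chyp} equals $S\cdot\prod_s(u-a_s)$, where
\begin{equation}\label{S}
S=\Res\Bigl(\frac{K\,\widehat P_{\underline\tau}}{\prod_{i,j=1}^\mu(u+t_i+t_j)}\;\prod_{k=1}^\mu\prod_{s=1}^m\frac{t_k+u-a_s}{t_k+a_s}\Bigr).
\end{equation}
The expansion in $u^{-1}$ is made before those in the $t_k^{-1}$, and the result is a polynomial in $u$ and~$a$.
\end{theorem}

For $r$ nodes $\underline\tau=A_0^r$ and $\mu=r-1$. Thus node polynomials and multiple point formulas, in all dimensions, come from the same variety of multiplication tables.

\section{Definition of the polynomials $P$ and $\widehat P$}\label{s4}

\subsection{Triangular multiplication tables}

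Let $N$ have a basis $e_1,\dots,e_\mu$, put $N_k=\langle e_k,\dots,e_\mu\rangle$, and let $B$ be the group preserving this flag. Denote by $t_k$ the first Chern class of the character $N_k/N_{k+1}$. Let $\Alg$ be the vector space of commutative multiplications $\psi$ on~$N$, associative or not, for which every $N_k$ is an ideal:
\[
e_ie_j=\sum_{k\ge j}q_{ij}^ke_k,\qquad i\le j .
\]
The hyperplane $q^k_{ij}=0$ has multidegree $t_k-t_i-t_j$. So the denominator of $K$ is the Euler class of~$\Alg$.

For an associative table put $A=\C\oplus N$. This unital algebra acts on the line $N_k/N_{k+1}$ through a point $p_k\in\Spec A$. Let $p_0$ be the point given by the ideal~$N$.

\begin{definition}
A \emph{model} of $\ue$ is an irreducible closed $B$-invariant subvariety $W\subset\Alg$ of associative tables, together with indices $k_1=0,k_2,\dots,k_r$, such that:
\begin{enumerate}
\item for a generic table in $W$, the scheme $\Spec A$ has exactly $r$ points $p_{k_1},\dots,p_{k_r}$, with local algebras of types $\eta_1,\dots,\eta_r$;
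\item a generic tuple of algebras of these types arises in this way from a table in~$W$.
\end{enumerate}
We denote by $P'$ the multidegree of $W$ in $\Alg$.
\end{definition}

Models exist. For individual algebras take $N=\fm_{Q_1}\times Q_2\times\dots\times Q_r$, choose a composition series by ideals, and let $W$ be the closure of the $B$-orbit of its table. For families, take a component of the variety of composition series that dominates the parameter space, and let $W$ be the closure of the set of its tables in adapted bases.

\subsection{Normalizing factor}

Take generic algebras $Q_j$ and $N=\fm_{Q_1}\times Q_2\times\dots\times Q_r$. Let $\Phi$ be the set of complete flags of ideals in $N$ whose tables belong to $W$ and for which $p_{k_j}$ is the point of $Q_j$ for all~$j$. It is a nonempty projective variety. It has pure dimension, being the generic fibre of the map~\eqref{g} below. As in~\cite{K17}, choose a homogeneous polynomial $P''(t)$ of degree $\dim\Phi$ with $\int_\Phi P''=1$, for instance a multiple of a power of an ample class. We set
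\[
P_\ue=P'P''.
\]
The theorems hold for every choice of $W$ and~$P''$. For $r=1$ we have $q_{ik}^k=0$ on~$W$. The factors with $j=k$ in~\eqref{K} then cancel against~$P'$, and we recover the formula of~\cite{K17} for a complete flag.

\subsection{The hypersurface case}

The module of differentials $\Omega_A$ is the cokernel of
\begin{equation}\label{pres}
d_\psi:A\otimes\Sym^2N\to A\otimes N,\qquad
h\otimes(x\odot y)\mapsto h\otimes xy-hx\otimes y-hy\otimes x .
\end{equation}
Let $W$ be a model of~$\underline\tau$. Let $\widehat W\subset\Alg\times(A\otimes\Sym^2N)$ be the closure of the set of pairs $(\psi,\kappa)$ with $\psi\in W$ generic and $d_\psi\kappa=0$. An additional torus scales $\kappa$ with weight~$u$. We denote the multidegree of $\widehat W$ by $\widehat P'(t,u)$ and set
\[
\widehat P_{\underline\tau}=\widehat P'P''.
\]

\section{Hilbert scheme and connected parts of local integrals}\label{s5}

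We use equivariant Chow groups~\cite{EG} and refined intersection products~\cite{F}.

\subsection{Twisted fundamental classes}

To prove both theorems at once we allow a twist. For a bundle $\cV$ with roots $v_i$ put $e_u(\cV)=\prod(u+v_i)$. This class is invertible as a Laurent series in~$u^{-1}$, so it extends to sheaves with finite locally free resolutions.

Let $H$ be an irreducible variety with a bundle of algebras $A=\cO_H\oplus N$. Let $\Theta$ be either the zero sheaf or $\Omega=\Omega_{A/\cO_H}$. Both commute with base change. Choose a proper birational $\nu:H'\to H$ such that $\nu^*\Theta$ has a locally free resolution of length at most one. For $\Theta=\Omega$ one can take the closure of the graph of $\ker d_\psi$ in the Grassmann bundle. There the image $\cR$ of~\eqref{pres} is locally free, and the resolution is $\cR\to A\otimes N$. Set
\[
[H]^\Theta=\nu_*\bigl(e_u(\nu^*\Theta)^{-1}\cap[H']\bigr).
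\]
An injective map of locally free sheaves remains injective after a dominant pullback to an irreducible variety. Hence $[H]^\Theta$ does not depend on $\nu$ and commutes with smooth pullback. For the same reason the projection formula gives
\begin{equation}\label{push}
g_*\bigl(\beta\cap[H_1]^\Theta\bigr)=[H]^\Theta
\end{equation}
if $g:H_1\to H$ is a proper surjection of irreducible varieties and $\beta$ is a polynomial in Chern classes, of degree $\dim H_1-\dim H$, with integral $1$ over the generic fibre.

Let $\Pi$ be the image of $[W]^\Theta$ in the equivariant Chow ring of~$\Alg$. Then
\begin{equation}\label{Pi}
\Pi=P'\quad\text{if }\Theta=0,\qquad
\Pi=\frac{\widehat P'}{\prod_{i=0}^\mu\prod_{j=1}^\mu(u+t_i+t_j)}\quad\text{if }\Theta=\Omega,
\end{equation}
where $t_0=0$. Indeed, the kernel of $A\otimes\Sym^2N\to\cR$ is a subbundle of class $e_u(\cR)$, and its total space maps properly and birationally onto~$\widehat W$.

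\subsection{Local integrals}

Let a torus act on $E=\C^m$, $m\ge1$, with independent weights $a_1,\dots,a_m$. Let $F$ be a vector space with further independent weights $b_1,\dots,b_n$. Define $H_J(E)$ as in Section~\ref{s2} and let $A_J$ be its bundle of algebras. The projection $p:H_J(E)\to E^J$ is proper. We write $\int\alpha=p_*\alpha/e(E)^{|J|}$; this is also the sum of the fixed point contributions of~$\alpha$. Put
\[
\sigma_J(a;b)=\int_{[H_J(E)]^\Theta}e(A_J\otimes F),\qquad
\rho(a;b)=\frac{e(E)}{e(F)}\,\sigma^c_{\{1,\dots,r\}} .
\]

\begin{lemma}\label{poly}
The coefficients of $\rho$, as a series in $u^{-1}$, are polynomials in $a$ and~$b$.
\end{lemma}

\begin{proof}
Each $A_J$ has a trivial summand. So $e(F)$ divides every~$\sigma_J$, and hence every connected part. It remains to show that $e(E)\sigma^c_{\{1,\dots,r\}}$ has no poles. If some $H_{\{j\}}(E)$ is empty this expression is zero, so assume that none is.

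Choose modifications $H'_J\to H_J(E)$ as above. Taking unions defines a rational map from $\prod_jH_{\{j\}}(E)$ to $\prod_JH'_J$. Let $G$ be an equivariant projective resolution of the closure of its graph. It is proper over $E^r$ and maps birationally to $H'_{J_1}\times\dots\times H'_{J_s}$ for each partition of $\{1,\dots,r\}$. Therefore
\[
\sigma^c_{\{1,\dots,r\}}=\int_G\epsilon^c_{\{1,\dots,r\}},\qquad
\epsilon_J=e_u(\Theta_J)^{-1}\prod_{i=1}^ne_{b_i}(A_J).
\]
Let $G_J\subset G$ be the locus where all $x_j$, $j\in J$, coincide. It suffices to show that $\epsilon^c_{\{1,\dots,r\}}$ is supported on~$G_{\{1,\dots,r\}}$. Its direct image in $E^r$ is then supported on the diagonal, and so is divisible by $e(E)^{r-1}$.

The subschemes $Z_J$ over $G$ satisfy $Z_I\subset Z_J$ for $I\subset J$, since this is a closed condition. Let $\cV_I$ stand for $A_I$ or for~$\Theta_I$, with $\cV_\emptyset=0$. The restriction maps make $(\cV_I)_{I\subset J}$ a commutative cube. We claim that its total complex is exact outside~$G_J$.

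Near a point outside $G_J$ there is a splitting $J=J'\sqcup J''$ into nonempty sets such that $Z_{J'}$ and $Z_{J''}$ are disjoint. For $I\subset J$ the inclusion $Z_{I\cap J'}\sqcup Z_{I\cap J''}\subset Z_I$ is an equality, because both sides are flat of the same degree. So the cube is the direct sum of the cubes $(\cV_{I\cap J'})$ and $(\cV_{I\cap J''})$. Each of them has a direction in which all maps are identities, and the claim follows.

Work with Laurent series in $u^{-1}$ and the~$b_i^{-1}$, where the $\epsilon_I$ are invertible. For $|J|\ge2$ define
\[
1+\theta_J=\prod_{\emptyset\ne I\subset J}\epsilon_I^{(-1)^{|J|-|I|}} .
\]
By the claim, $\theta_J$ vanishes outside~$G_J$, so it is supported on~$G_J$. M\"obius inversion gives
\[
\epsilon_J=\prod_{j\in J}\epsilon_{\{j\}}\prod_{I\subset J,\ |I|\ge2}(1+\theta_I).
\]
Expand the last product as a sum over hypergraphs with vertex set~$J$. Decomposing hypergraphs into components shows that $\epsilon_J^c$ is the sum over the connected ones. Since $G$ is smooth, the term of a hypergraph is supported on the intersection of the $G_I$ over its edges~$I$. For a connected hypergraph this intersection is~$G_J$.
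\end{proof}

\begin{lemma}\label{cancel}
We have $\rho(a,x;b,x)=\rho(a;b)$.
\end{lemma}

\begin{proof}
It is enough to prove the same for each~$\sigma_J$. Let $\C_x$ be the line of weight~$x$. The last coordinate on $E\oplus\C_x$ gives an invariant section of $A_J\otimes\C_x$ over $H_J(E\oplus\C_x)$. Its zeros lie in the open set $O$ where the projection to $E$ embeds~$Z$.

Such a $Z$ is the graph of a function on an isomorphic subscheme of~$E$. Hence $O$ is the total space of $A_J\otimes\C_x$ over~$H_J(E)$, and our section is the tautological one. The class $[O]^\Theta$ is the pullback of $[H_J(E)]^\Theta$. Thus the additional factor $e(A_J\otimes\C_x)$, applied to $[H_J(E\oplus\C_x)]^\Theta$, gives $[H_J(E)]^\Theta$.
\end{proof}

Let $H^0\subset H_{\{1,\dots,r\}}(E)$ be the locus $x_1=0$. On it $A=\cO\oplus N$, where $N$ is the ideal of the origin.

\begin{lemma}\label{zero}
If $b_n=0$, then $\rho=\int_{[H^0]^\Theta}e(N\otimes F)$.
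\end{lemma}

\begin{proof}
The difference $\sigma_{\{1,\dots,r\}}-\sigma^c_{\{1,\dots,r\}}$ is a combination of products of at least two~$\sigma_J$, so it is divisible by~$e(F)^2$. It therefore does not contribute to $\rho$ at $b_n=0$. Translation gives $H_{\{1,\dots,r\}}(E)=E\times H^0$, whence $\sigma_{\{1,\dots,r\}}=\frac{e(F)}{e(E)}\int_{[H^0]^\Theta}e(N\otimes F)$.
\end{proof}

\section{Passage to the non-associative Hilbert scheme}\label{s6}

Let $\Alg^\nil\subset\Alg$ be the subspace where $q^k_{ik}=0$ for all $i\le k$. Its multidegree is $\prod_{i\le k}(-t_i)$. Kazarian's non-associative Hilbert scheme~\cite{K17} for these tables is
\[
\cM=\{(\psi,\phi)\in\Alg^\nil\times\Hom(E^\vee,N):\ \psi\oplus\phi\text{ is onto }N\}/B .
\]
We recall how to integrate over it. Put $D_k=(N/N_{k+1})^\vee$. The dual of $\psi\oplus\phi$ embeds $D_k$ in $E\oplus\Sym^2D_{k-1}$. So $\cM$ is a tower of projective bundles, whose $k$th step chooses the line $D_k/D_{k-1}$ in $(E\oplus\Sym^2D_{k-1})/D_{k-1}$. The projective bundle formula gives, for any polynomial~$h(t)$,
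\begin{equation}\label{tower}
\int_\cM h=\Res\frac{h\,K^\nil}{\prod_{k,s}(t_k+a_s)},\qquad
K^\nil=\frac{\prod_{i<k}(t_k-t_i)}{\prod_{i\le j<k}(t_k-t_i-t_j)}=K\prod_{i\le k}(-t_i).
\end{equation}

For a model $W$ set
\[
\widetilde H=\{(\psi,\phi)\in W\times\Hom(E^\vee,N):\ \phi(E^\vee)\text{ generates the algebra }N\}/B .
\]
A generating pair with $\psi$ associative is the same as a chain of subschemes $\{0\}=Z_0\subset\dots\subset Z_\mu\subset E$ of lengths $1,\dots,\mu+1$, together with an adapted basis of~$N$. Thus $\widetilde H$ is a closed subvariety of the nested Hilbert scheme, irreducible or empty. For $r>1$ it is not compact unless it is empty. Equivariant classes on $W$ have flat pullbacks to~$\widetilde H$, and $[W]^\Theta$ pulls back to $[\widetilde H]^\Theta$.

The next observation connects $\widetilde H$ with~$\cM$.

\begin{lemma}\label{nil}
An associative table lies in $\Alg^\nil$ if and only if $q_{11}^1=q_{22}^2=\dots=q_{\mu\mu}^\mu=0$.
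\end{lemma}

\begin{proof}
If these coordinates vanish, then $N_k^2\subset N_{k+1}$ for all~$k$, so $x^{2^\mu}=0$ for each $x\in N$. A nilpotent element acts by zero on the line $N_k/N_{k+1}$. The converse is trivial.
\end{proof}

\begin{proposition}\label{residue}
If a polynomial $h(t)$ is divisible by $t_1\cdots t_\mu$, then
\[
\int_{[\widetilde H]^\Theta}h=\Res\frac{h\,K\,\Pi}{\prod_{k,s}(t_k+a_s)} .
\]
\end{proposition}

\begin{proof}
The coordinate $q_{kk}^k$ is the multiplication on $N_k/N_{k+1}$. It is therefore an invariant section of a line bundle of class~$-t_k$. Let $\zeta$ be the refined intersection of $[W]^\Theta$ with the zero locus of these $\mu$ sections. The intersection need not be proper. By Lemma~\ref{nil}, $\zeta$ is an equivariant class on $W^\nil=W\cap\Alg^\nil$. Let $\Pi^\nil$ be its image in the Chow ring of~$\Alg^\nil$. Pushing forward to $\Alg$ we get
\[
\Pi^\nil\prod_{i\le k}(-t_i)=\Pi\prod_k(-t_k),\qquad\text{that is,}\qquad
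K^\nil\,\Pi^\nil=K\,\Pi\prod_k(-t_k).
\]

Let $\widetilde H^\nil\subset\widetilde H$ be the locus where $\psi\in W^\nil$. By Nakayama's lemma, $\phi(E^\vee)$ generates a nilpotent associative algebra exactly when $\psi\oplus\phi$ is onto. So $\widetilde H^\nil$ is also the closed subset of $\cM$ where $\psi\in W^\nil$, and in particular it is compact.

Let $\zeta_E$ be the flat pullback of $\zeta$ to~$\widetilde H^\nil$. Flat pullback commutes with refined intersections and with direct images under closed embeddings. Hence the image of $\zeta_E$ in $\widetilde H$ is $\prod_k(-t_k)\cap[\widetilde H]^\Theta$, and its image in $\cM$ is $\Pi^\nil\cap[\cM]$. Writing $h=h_0\prod_k(-t_k)$, we obtain
\begin{equation}\label{zeta}
\int_{[\widetilde H]^\Theta}h=\int_{\zeta_E}h_0=\int_\cM h_0\,\Pi^\nil .
\end{equation}
Now apply~\eqref{tower}.
\end{proof}

\section{The final computation of the residual polynomials}\label{s7}

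\begin{proposition}\label{local}
For all $m$ and $n$,
\[
\rho(a;b)=\Res\Bigl(K\,\Pi\,P''\prod_{k=1}^\mu\frac{\prod_j(t_k+b_j)}{\prod_s(t_k+a_s)}\Bigr).
\]
\end{proposition}

\begin{proof}
Let $\delta(a;b)$ be the difference of the two sides. By Lemmas~\ref{poly} and~\ref{cancel}, its coefficients are polynomials and $\delta(a,x;b,x)=\delta(a;b)$. We may therefore take $m$ large. Putting $x=0$, we also get
\[
\delta(a;b)=\delta(a,x;b,0)\big|_{x=0}.
\]
So it suffices to treat the case where the last weight of $F$ is zero and the weights of $E$ are independent.

Sending a chain to $Z_\mu$ with the marked points $p_{k_1},\dots,p_{k_r}$ defines a proper map
\begin{equation}\label{g}
g:\widetilde H\to H^0 .
\end{equation}
It takes values in $H^0$ by the first property of a model and is onto by the second. Its generic fibre is~$\Phi$. Lemma~\ref{zero} and~\eqref{push} give
\[
\rho=\int_{[\widetilde H]^\Theta}P''\prod_{k,j}(t_k+b_j).
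\]
One of the $b_j$ is zero, so the integrand is divisible by $t_1\cdots t_\mu$, and Proposition~\ref{residue} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $\Theta=0$ and localize~\eqref{test}. A fixed point of $H_J(M)$ distributes the labels among the fixed points $p$ of~$M$, giving a decomposition $J=\bigsqcup_pJ_p$. Disjoint union identifies an invariant neighbourhood of it with an open subset of $\prod_pH_{J_p}(T_pM)$. Moreover, $F$ is equivariantly isomorphic to the constant bundle $F_p$ on the affine chart at~$p$. Hence, with $\sigma_\emptyset=1$,
\[
n_J(f)=\sum_{J=\bigsqcup J_p}\ \prod_p\sigma_{J_p}(T_pM;F_p).
\]
Expressing each factor through connected parts, we find
\begin{equation}\label{sum}
n^c_J(f)=\sum_p\sigma^c_J(T_pM;F_p).
\end{equation}
Let $R$ be the right hand side of~\eqref{roots}. By Proposition~\ref{local}, for $J=\{1,\dots,r\}$ the sum~\eqref{sum} is the localization formula for $\int_Me(F)R=f_*R$. Lemma~\ref{unique} gives $R=R_\ue$.
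\end{proof}

\begin{proof}[Proof of Corollary~\ref{vanish}]
Let $F$ have rank $m+\ell-1$. Apply~\eqref{roots} to $F\oplus\C$. Proposition~\ref{residue} and~\eqref{zeta} give
\[
R_\ue(c(F-E))=(-1)^\mu\int_{\zeta_E}P''\,e(N\otimes F).
\]
Let $\mathcal J$ be the space of $\mu$-jets $(E,0)\to(F,0)$. The bundle $N\otimes F$ has a tautological section over $\widetilde H^\nil\times\mathcal J$. At a zero of this section the local algebra of the jet has a quotient of dimension $\mu+1$. So the displayed class vanishes on the open set of jets whose local algebra has dimension at most~$\mu$. This holds equivariantly for the maximal torus, hence in the equivariant cohomology for the group of coordinate changes. Pulling back along the jet section of the map proves the assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{hyp}]
We use the varieties $H_J$ of the tuple~$\underline\tau$, and test maps with $F=L$ a line bundle.

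Suppose that $\cO/I$ is isomorphic to the Tjurina algebra of~$g_j$. After a change of coordinates, $I=(g_j,\partial g_j)$. The germs $s$ with $(s,\partial s)\subset I$ form a linear space, the primitive ideal of~\cite{Pe}. Equality $(s,\partial s)=I$ is an open condition on this space and holds for $s=g_j$. By the Mather--Yau theorem~\cite{MY}, isolated hypersurface singularities in $m$ variables with isomorphic Tjurina algebras are contact equivalent. So a generic $s$ in this space has the singularity~$g_j$, and $s$ determines~$I$.

Over $H_J(M)$ consider the map sending $s\in V$ to the restriction of its $1$-jet to~$Z$. Pass to a modification on which the image $\cP$ of this map is locally free. By the preceding paragraph, the kernel of $V\to\cP$ is a bundle birational to the variety of tuples defining~$n_J(f)$. Thus $n_J(f)=\int e(\cP)$.

The image $\cP$ does not change if global sections are replaced by local ones, because $V$ surjects onto $H^0(L/I_Z^2L)$. In a chart $E$, with $L$ trivialized, the conormal sequence gives an exact sequence
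\[
0\to\cP\to A\oplus(E^\vee\otimes A)\to\Omega\to0,
\]
where the last map is $(h,\omega)\mapsto\omega-dh$. Consequently the local integral of $e_u(\cP)$ is $\sigma_J$ for $\Theta=\Omega$ and
\[
b=(u,\,u-a_1,\dots,u-a_m).
\]
This substitution is legitimate, since the coefficients of $\sigma_J$ have bounded degree in~$b$. Under it, Proposition~\ref{local} and~\eqref{Pi} turn $\rho$ into~$S$: the factors $t_k+u$ cancel those with $i=0$ in~\eqref{Pi}.

The bundle $\cP$ surjects onto the space of $1$-jets at a marked point. So each local integral is a polynomial in $u$ divisible by $u\prod_s(u-a_s)$. Together with Lemma~\ref{poly}, this shows that $S$ is a polynomial. Finally, localization gives~\eqref{sum} as before, so that
\[
n^c_{\{1,\dots,r\}}(f)=\int_Mu\,S\prod_s(u-a_s)=f_*\Bigl(S\prod_s(u-a_s)\Bigr).
\]
Lemma~\ref{unique} with $n=1$ completes the proof.
\end{proof}

\section{Examples and computations}\label{s8}

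\subsection{Double points, triple points and two nodes}

For $A_0^2$ we have $\mu=1$, $W=\Alg$ and $KP=-1/t_1$. Thus $R_{A_0^2}=-c_\ell$, which is the double point formula.

For $A_0^3$ the model is the quadric $q_{11}^1q_{12}^2+q_{11}^2q_{22}^2=(q_{12}^2)^2$. Its multidegree is $-2t_1$, and $P''=1$. We recover the triple point formula:
\[
KP=\frac{2(t_2-t_1)}{t_1t_2(t_2-2t_1)},\qquad
R_{A_0^3}=2c_\ell^2+\sum_{k\ge1}2^kc_{\ell+k}c_{\ell-k}.
\]

For two nodes $d_\psi$ is generically injective, so $\widehat P=(u+2t_1)(u+3t_1)$. Formula~\eqref{S} gives
\[
S=-(3m+1)u+6(a_1+\dots+a_m),
\]
in agreement with~\cite{K03}.

\subsection{Pairs of singular points}

Let $\eta$ be a type whose maximal ideal satisfies $\fm^3=0$, with $\dim\fm/\fm^2=i$ and $\dim\fm^2=k$. Its multiplication maps form an invariant subset of $\Hom(\Sym^2\C^i,\C^k)$. Let $V_\eta$ be the closure of this subset, and $p_\eta(x_1,\dots,x_i;z_1,\dots,z_k)$ its multidegree. This is the polynomial that enters the Thom series of $\eta$ in~\cite{K17}. For the pair $(\eta,\Sigma^j)$ we name the variables
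\[
(t_1,\dots,t_\mu)=(t,\ x_1,\dots,x_i,\ y_1,\dots,y_j,\ z_1,\dots,z_k).
\]
Products below run over all variables of the groups that occur in them.

\begin{proposition}\label{pairs}
Assume that $k=0$, or $j\ge i+k-1$, or $k=1$ and the multiplication of $\eta$ is a nondegenerate quadratic form. Then for $(\eta,\Sigma^j)$ one can take
\[
\widetilde KP=-\frac{\prod x^{i}\ \prod y^{i+j}}{t\prod(x-2t)\prod(y-2t)\prod(y-x-t)}\cdot\Xi,
\]
where
\[
\Xi=\frac{p_\eta\,\prod z^{i+j+k}\ \prod(z-x-2t)}{\prod(z-2t)\prod(z-x-t)\prod(z-y-t)\prod_z\prod_{p\le p'}(z-x_p-x_{p'})}.
\]
\end{proposition}

\begin{proof}
Write $N=\C e\oplus U_1\oplus U_2\oplus U_3$, with the $U$'s of dimensions $i,j,k$. Consider the tables whose only nonzero products are
\[
e^2=qe+v_1+v_2+v_3,\qquad e\xi=\alpha\xi+\gamma\xi,\qquad ew=qw+\alpha'w,\qquad \xi\xi'=\beta(\xi,\xi')
\]
for $\xi,\xi'\in U_1$ and $w\in U_2$. The parameters are $q\in\C$, $v_s\in U_s$, linear maps $\alpha:U_1\to U_2$, $\alpha':U_2\to U_3$, $\gamma:U_1\to U_3$, and $\beta\in V_\eta$. These tables form a $B$-invariant variety, the product of $V_\eta$ and a vector space. The weights of the parameters are $-t$ and the remaining factors of the two denominators.

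The only associativity condition that is not automatic is $(ee)\xi=e(e\xi)$, that is,
\begin{equation}\label{ass}
q\gamma+\beta(v_1,\cdot)=\alpha'\alpha .
\end{equation}
These are $ik$ equations of weights $z-x-2t$. For $q\ne0$ they determine~$\gamma$, so they cut out a reduced irreducible variety. Let $W$ be its closure. For $q\ne0$ the generalized eigenspaces of $e$ split $A$ into a local algebra with multiplication $\beta$ and a copy of~$\Sigma^j$. Hence $W$ is a model, with $k_2=1$.

We check that~\eqref{ass} has no other components. It suffices to show that, within the hyperplane $q=0$, its solutions have codimension at least~$ik$. For $k=0$ there is nothing to prove. Suppose that $j\ge i+k-1$, and fix $\beta$ and~$v_1$. The solutions with $\alpha'$ of rank $s$ have codimension at least
\[
(j-s)(k-s)+si=ik+(k-s)(j-s-i)\ge ik .
\]
In the third case $V_\eta$ is the space of all quadratic forms. If $(v_1,\alpha')\ne0$, then~\eqref{ass} imposes $i$ independent linear conditions on $(\beta,\alpha)$. The locus $(v_1,\alpha')=0$ has codimension $i+j\ge i$. Thus in all cases the class of $W$ in the vector space of parameters is $p_\eta\prod(z-x-2t)$.

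For a generic table, $U_1\oplus U_2\oplus U_3$ is the nilradical, $U_3$ is its square, and $U_2\oplus U_3$ is the sum of $U_3$ and the maximal ideal of~$\Sigma^j$. So $\Phi$ is a product of three complete flag varieties, and we take
\[
P''=\prod_px_p^{i-p}\prod_py_p^{j-p}\prod_pz_p^{k-p}.
\]
Multiplying by the numerator of $\widetilde K$ gives the stated monomials.
\end{proof}

\subsection{The Porteous formula for two points}

For $k=0$ we have $\Xi=1$. So the residual polynomial of two points with kernels of dimensions $i$ and $j$ has, in the Schur basis and for all~$\ell$, the generating function
\[
\Sigma^i\Sigma^j:\qquad
-\frac{(x_1\cdots x_i)^i\,(y_1\cdots y_j)^{i+j}}{t\,\prod(x-2t)\prod(y-2t)\prod(y-x-t)} .
\]
For $j=0$ it equals $-\sum_{s\ge0}2^st^{s-1}(x_1\cdots x_i)^{i-1}h_s(x_1^{-1},\dots,x_i^{-1})$, where $h_s$ is the complete symmetric function. The factor depending on $x$ is the Schur function of $(i-1,\dots,i-1,i-1-s)$. By the skew-symmetry of determinants it can be replaced by the corresponding monomial. The terms with $s<i$ give determinants with two equal rows, and we obtain
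\[
R_{\Sigma^iA_0}=-\sum_{s=i}^{\ell+i}2^s\,\Delta_{\ell+s,\,(\ell+i)^{i-1},\,\ell+i-s}\qquad(i\ge1).
\]
Here $(\ell+i)^{i-1}$ denotes $i-1$ equal entries. For $i=2$ compare~\cite{MR}.

Proposition~\ref{pairs} also covers $A_2\Sigma^j$ and $I_{2,2}\Sigma^j$ for all~$j$, with $p_\eta=1$; here $I_{2,2}=\C[x,y]/(x^2,y^2)$. The first expansions are
\begin{align*}
\ell=1:&\quad R_{A_1A_0}=-2\Delta_{2,1}-4\Delta_3=-2(c_1c_2+c_3),\\
\ell=0:&\quad R_{A_1A_1}=-4\Delta_{1,1}-6\Delta_2=-2(2c_1^2+c_2),\\
\ell=0:&\quad R_{A_2A_1}=-6\Delta_{1,1,1}-24\Delta_{2,1}-24\Delta_3=-6(c_1^3+2c_1c_2+c_3).
\end{align*}
They agree with the values found by interpolation in~\cite{K03}.

\section{Final remarks and open questions}\label{s9}

The proof of Proposition~\ref{residue} accounts for the resemblance between residual polynomials and Thom polynomials. It shows that
\[
KP_\ue=\frac{(-1)^\mu}{t_1\cdots t_\mu}\,K^\nil\,\Pi^\nil P''\qquad(\Theta=0).
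\]
Up to sign and a shift of $\ell$ by one, the residual series is thus the Thom series of the class $P''\cap\zeta$, which lives on nilpotent algebras. It would be useful to decompose this class into contributions of individual collisions.

The series of Theorem~\ref{main} are written in relative Chern classes, whereas~\eqref{S} is expanded at $u=\infty$. Does the expansion with $u\ll t_1$ give the same result? If so, it would express $S$ directly as a polynomial in the Legendre characteristic classes of~\cite{K03}. One may also ask for a version of Theorem~\ref{hyp} for complete intersections, with Tjurina modules in place of Tjurina algebras.

\end{document}
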